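\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\def\CC{\mathbf{C}}
\def\WW{\mathbb{W}}
\def\LL{\mathbb{L}}
\def\Tt{\mathscr{T}}
\def\Nn{\mathscr{N}}
\def\Ss{\mathscr{S}}
\def\Oo{\mathscr{O}}
\def\U{\mathrm{U}}
\def\Sp{\mathrm{Sp}}
\def\GL{\mathrm{GL}}
\def\Hom{\mathrm{Hom}}
\def\Ad{\mathrm{Ad}}
\def\vol{\mathrm{vol}}
\def\Gram{\mathrm{Gram}}
\def\s{\sigma}
\def\ka{\kappa}
\def\la{\lambda}
\def\La{\Lambda}

\title{Good $p$-adic symmetric pairs with unbounded multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Aizenbud and Gourevitch conjectured that a symmetric pair over a local field of characteristic zero satisfies the Gelfand--Kazhdan criterion as soon as its closed double cosets are stable under the natural anti-involution. They also conjectured that every symmetric pair is regular. We show that both conjectures are false over every $p$-adic field. For a quadratic extension $E$, the subgroup $\Sp_{2n}(E)$ of the non-split inner form of $\Sp_{4n}$ satisfies the condition on closed double cosets, but it is never a Gelfand subgroup, and its largest multiplicity tends to infinity with $n$. The invariant forms are given by integrals whose convergence comes from the Cartan decomposition of $p$-adic symmetric spaces.
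\end{abstract}

\maketitle

\section*{Introduction}

Let $F$ be a finite extension of $\mathbf{Q}_p$, where $p$ is any prime. Let $G$ be the group of $F$-points of a reductive group, $\s$ an involution defined over $F$, and $H$ its group of fixed points. The \emph{multiplicity} of an irreducible smooth complex representation $\pi$ of $G$ is:
\[
m(\pi)=\dim\Hom_H(\pi,\CC).
\]
One calls $(G,H)$ a \emph{Gelfand pair} if all multiplicities are at most $1$. One calls it a \emph{GK pair} if every $H$-bi-invariant distribution on $G$ is invariant under $g\mapsto\s(g)^{-1}$. By the criterion of Gelfand and Kazhdan \cite{GK,Pr}, a GK pair satisfies $m(\pi)m(\pi^\vee)\leqslant1$ for all $\pi$.

Following Aizenbud and Gourevitch \cite{AG1}, the pair is \emph{good} if every closed $(H,H)$-double coset is stable under $g\mapsto\s(g)^{-1}$. They also introduced a condition on the tangent space of $G/H$, called \emph{regularity} (see Definition \ref{defreg}). They stated the following conjectures for all local fields of characteristic zero, and proved that the second implies the first:
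\begin{itemize}
\item[(C1)] every good symmetric pair is a GK pair;
\item[(C2)] every symmetric pair is regular.
\end{itemize}

These statements have been verified for many classical pairs, beginning with the work of Jacquet and Rallis \cite{JR}; see \cite{AG1,AG2}. Carmeli \cite{Car} studied good pairs, under the name of stable pairs, by cohomological methods. Over $\CC$, (C1) implies a conjecture of van Dijk. For this case we refer to Rubio \cite{Ru} and to the recent preprints \cite{Reg,Ge}. For general $p$-adic symmetric pairs of large residue characteristic, Dagan \cite{Da} has bounded the multiplicities independently of the representation. The result closest to our examples is a positive one: Zhang \cite{Zh} proved that $(\Sp_{4n}(F),\Sp_{2n}(E))$ is a Gelfand pair for any quadratic extension $E$ of $F$. We know of no earlier counterexample to (C1) or (C2).

We consider an inner form of Zhang's pair. Let $D$ be the quaternion division algebra over $F$, and $G_n$ the isometry group of the hermitian space of dimension $2n$ over $D$. This is the non-split inner form of $\Sp_{4n}$. It has an involution whose group of fixed points is $H_n=\Sp_{2n}(E)$. Our first result disproves (C1) (see Proposition \ref{good} and \S\ref{proofA}).

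\begin{theo}\label{ThA}
For every $n\geqslant1$, the pair $(G_n,H_n)$ is good, and $G_n$ has an irreducible unitary representation of multiplicity at least $2$. This pair is neither a Gelfand pair nor a GK pair.
\end{theo}

Our main result says that goodness gives no bound at all, even for absolutely almost simple groups (see \S\ref{proofB}).

\begin{theo}\label{ThB}
Let $d\geqslant1$. For all sufficiently large $n$, the group $G_n$ has an irreducible representation $\pi$ with $\dim\Hom_{H_n}(\pi,\CC)\geqslant d$.
\end{theo}

The smallest member of the family disproves (C2) (see \S\ref{proofC}).

\begin{theo}\label{ThC}
The pair $(G_1,H_1)$ is not regular.
\end{theo}

To prove Theorem \ref{ThB}, we lift a representation of $G_m$ to the isometry group of a large skew-hermitian space $W$, and then to $G_n$ for a still larger $n$. The space $W$ comes by extension of scalars from \emph{two} non-isometric spaces over $E$. Each of them carries a copy of the original invariant forms, so that a round trip doubles the multiplicity.

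Each passage requires integrating over a symmetric space, against a coefficient of an arbitrary irreducible representation. Here we rely on the idea of Delorme and S\'echerre \cite{DS}. They cover the Bruhat--Tits building by $\s$-stable apartments, and so reduce any point of $G/H$, up to a compact set, to a point of a $\s$-split torus. When a lattice moves along such a torus, its intersection with an eigenspace of the involution shrinks exponentially. Volumes and coefficients grow at most exponentially along the same torus. Hence a high enough power of the volume of this intersection makes the integral converge (Proposition \ref{conv}).

The construction of the lift is that of Howe and Li \cite{Li} in the stable range. Moving periods through a dual pair is a known technique; see for instance Gan and Gomez \cite{GG}. The growth estimate for coefficients is found in Lagier \cite{La} and Kato--Takano \cite{KT}. We give the arguments in the form that we need, and we do not use Howe duality. Our results leave (C1) and (C2) open over $\mathbf{R}$, and for quasi-split $p$-adic groups.

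In \S1 we define the pairs and prove that they are good. The convergence estimate is the subject of \S2, and the lift is constructed in \S3. Theorems \ref{ThA} and \ref{ThB} are proved in \S4. In \S5 we examine the case $n=1$, first on the Lie algebra and then on the Bruhat--Tits tree.

\section{The symmetric pairs}

\subsection{}
Fix a quadratic extension $E$ of $F$, a nonzero $\iota\in E$ with $\bar\iota=-\iota$, and an element $b\in F^\times$ which is not a norm from $E$. We write:
\[
D=E\oplus\ka E,\qquad \ka^2=b,\qquad \ka a=\bar a\ka\quad(a\in E).
\]
The canonical involution of $D$ extends that of $E$, and $\bar\ka=-\ka$.

By a \emph{space} we mean a finite-dimensional right $D$-vector space $M$ with a nondegenerate hermitian or skew-hermitian form $h$, such that $h(vd,v'd')=\bar d\,h(v,v')\,d'$. Its isometry group is denoted by $\U(M)$.

\begin{defi}
An \emph{$E$-form} of $M$ is an $E$-subspace $T$ such that $M=T\oplus T\ka$, and such that $h(T,T)\subset\ka E$ in the hermitian case and $h(T,T)\subset E$ in the skew-hermitian case.
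\end{defi}

Given $T$, let $j$ be the $D$-linear map such that $j(t)=t\iota$ for $t\in T$. It is a similitude with scalar square, so $\s(g)=jgj^{-1}$ is an $F$-involution of $\U(M)$. The $F$-linear map $\tau(v)=j(v)\iota^{-1}$ equals $1$ on $T$ and $-1$ on $T\ka$, and $\s(g)=\tau g\tau$. Thus the group of fixed points of $\s$ is the stabilizer of $T$.

\subsection{}
Let $(Y,\langle\ ,\ \rangle)$ be a symplectic space of dimension $2n$ over $E$. We make $V_n=Y\otimes_ED$ into a hermitian space by setting, for $y,y'\in Y$:
\begin{equation}\label{formV}
h(y,y')=\ka\langle y,y'\rangle,\quad
h(y,y'\ka)=b\,\overline{\langle y,y'\rangle},\quad
h(y\ka,y'\ka)=-b\ka\,\overline{\langle y,y'\rangle}.
\end{equation}
This space is hyperbolic. Both $Y$ and $Y\ka$ are $E$-forms, and they define the same involution of $G_n=\U(V_n)$. Its group of fixed points is $H_n=\Sp(Y)$. The groups $G_n$ and $H_n$ are perfect.

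\begin{prop}\label{good}
The pair $(G_n,H_n)$ is good.
\end{prop}

\begin{proof}
Let $\mathbf{H}$ be the algebraic $F$-group underlying $H_n$. Suppose that $H_ngH_n$ is closed. Then $x=g\s(g)^{-1}$ is semisimple \cite[\S7.2]{AG1}. By \cite[Theorem 7.5]{Ri}, it is conjugate under $\mathbf{H}(\bar F)$ to an element of a torus on which $\s$ acts by inversion. Taking a square root in this torus, we find $a\in\mathbf{H}(\bar F)g\mathbf{H}(\bar F)$ such that $\s(a)^{-1}=a$. Therefore the variety:
\[
\{(s,s')\in\mathbf{H}\times\mathbf{H}\ |\ sgs'^{-1}=\s(g)^{-1}\}
\]
is not empty. It is a torsor under the centralizer $\mathbf{H}_x$ of $x$ in $\mathbf{H}$.

Over $\bar F$, our group becomes that of a symplectic space $(\mathbf{V},B)$. The involution $\s$ becomes conjugation by an involution $e\in\Sp(\mathbf{V})$, and $exe=x^{-1}$. Let $\mathbf{V}_\mu$ be an eigenspace of $x$. If $\mu\neq\pm1$, then $e$ exchanges $\mathbf{V}_\mu$ and $\mathbf{V}_{\mu^{-1}}$, and $B(v,ev')$ is a symplectic form on $\mathbf{V}_\mu$. The pair $\{\mu,\mu^{-1}\}$ contributes the symplectic group of this form to $\mathbf{H}_x$. If $\mu=\pm1$, the contribution is the product of the symplectic groups of the two eigenspaces of $e$ in $\mathbf{V}_\mu$.

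Thus $\mathbf{H}_x$ is semisimple and simply connected. Kneser's theorem \cite{Kn} gives $H^1(F,\mathbf{H}_x)=1$, so the torsor has an $F$-point.
\end{proof}

\subsection{}
An $E$-form $Z$ of a skew-hermitian space is itself a skew-hermitian space over $E$, and its stabilizer is the unitary group $\U(Z)$. The following lemma is where we use that $D$ is not split.

\begin{lemm}\label{twoforms}
Each of the following skew-hermitian spaces $W$ has two $E$-forms $Z_+$ and $Z_-$ which are not isometric over $E$:
\begin{itemize}
\item[(i)] the line $D$ with $h(d,d')=\bar d\iota d'$, for which $\U(W)=\U(Z_+)=\U(Z_-)$ is the compact group $E^1$ of elements of norm $1$;
\item[(ii)] the hyperbolic space of dimension $2l$, for any $l\geqslant1$.
\end{itemize}
\end{lemm}

\begin{proof}
We have $\bar\ka\iota\ka=b\iota$. In case (i) we may therefore take $Z_+=E$ and $Z_-=\ka E$. If $\bar d\iota d=\iota$, then $d$ has reduced norm $\pm1$, so it commutes or anticommutes with $\iota$. In the second case $d=\ka a$ with $ba\bar a=1$, which is impossible. Hence $\U(W)=E^1$.

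In case (ii), let $Z_+$ be hyperbolic of dimension $2l$ over $E$. Let $Z_-$ be the orthogonal sum of a hyperbolic space of dimension $2l-2$ and of a plane with an orthogonal basis $z_1,z_2$ such that:
\[
h(z_1,z_1)=\iota,\qquad h(z_2,z_2)=-b\iota.
\]
This plane is anisotropic over $E$, so $Z_-$ is not isometric to $Z_+$. But $z_1\ka+z_2$ is isotropic. Hence both $Z_+\otimes_ED$ and $Z_-\otimes_ED$ are hyperbolic.
\end{proof}

\section{Decay along the Cartan decomposition}

In this section $M$ is any space and $T$ is an $E$-form of $M$, with involution $\s$. We put $S=\U(M)$ and write $S_T$ for the stabilizer of $T$. We fix a Haar measure on $T$. It is invariant under $S_T$.

\subsection{}
We call a torus \emph{$(\s,F)$-split} if it is $F$-split and $\s$ acts on it by inversion. The Cartan decomposition is due to Delorme--S\'echerre \cite{DS} for odd $p$, and to Benoist--Oh \cite{BO} for all $p$. It provides a compact set $C\subset S$ and finitely many $(\s,F)$-split tori $A_i$ such that:
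\begin{equation}\label{cartan}
S=\bigcup_i C\,A_i\,S_T.
\end{equation}
After enlarging $C$, we may replace each $A_i$ by the lattice formed by the values of its cocharacters at a uniformizer.

Let $A$ be one of these tori. For $a\in A$, let $\|a\|$ be the maximum of $|\chi(a)|$ over the weights $\chi$ of $A$ in $M$. The number of points of the above lattice with $\|a\|\leqslant e^u$ is bounded by a polynomial in $u$. Below, the constants implied by $\ll$ do not depend on $a$.

\begin{lemm}\label{decay}
For any lattice $\La\subset M$, we have $\vol(T\cap a^{-1}\La)\ll\|a\|^{-1}$.
\end{lemm}

\begin{proof}
Since $\tau a\tau=a^{-1}$, the map $\tau$ exchanges the weight spaces $M_\chi$ and $M_{-\chi}$. Enlarging $\La$, we may assume that it is $\tau$-stable and is the sum of the $\La_\chi=\La\cap M_\chi$. Let $\Sigma$ contain one element of each pair of opposite nonzero weights. Then:
\[
T=(T\cap M_0)\oplus\bigoplus_{\chi\in\Sigma}\{v+\tau v\ |\ v\in M_\chi\}.
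\]
For $v\in M_\chi$, the vector $v+\tau v$ lies in $a^{-1}\La$ if and only if $v$ lies in both $\chi(a)^{-1}\La_\chi$ and $\chi(a)\La_\chi$. The volume is thus a constant multiple of:
\[
\prod_{\chi\in\Sigma}\min\bigl(|\chi(a)|,|\chi(a)|^{-1}\bigr)^{\dim_FM_\chi},
\]
and this product is at most $\|a\|^{-1}$.
\end{proof}

\subsection{}
Let $\pi$ be an irreducible smooth representation of $S$, and let $\la$ be an $S_T$-invariant linear form on it.

\begin{lemm}\label{growth}
For $v\in\pi$, there is an integer $c$ such that:
\[
|\la(\pi(a)^{-1}v)|\ll\|a\|^c
\quad\text{and}\quad
\vol(CaS_T/S_T)\ll\|a\|^c.
\]
\end{lemm}

\begin{proof}
Let $\mathfrak{s}$ be the Lie algebra of $S$. Choose a system of positive weights of $A$ in $\mathfrak{s}$, and let $A^+$ be the set of $a$ such that $|\alpha(a)|\leqslant1$ for all positive $\alpha$. Finitely many such sets cover $A$, so we may assume that $a\in A^+$.

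Let $\mathfrak{q}$ be the sum of the weight spaces of positive or zero weight. As $\s$ exchanges opposite weights, we have $\mathfrak{s}=\mathfrak{s}^\s+\mathfrak{q}$. Take a small lattice $\mathfrak{q}_0\subset\mathfrak{q}$, compatible with the weight decomposition, such that $\exp\mathfrak{q}_0$ fixes $v$. It is stable under $\Ad(A^+)$, and $S_T\exp\mathfrak{q}_0$ contains a compact open subgroup $K$. For $k=s\exp X\in K$, with $s\in S_T$ and $X\in\mathfrak{q}_0$, we get:
\[
\la(\pi(ka^{-1})v)=\la\bigl(\pi(a^{-1})\pi(\exp\Ad(a)X)v\bigr)=\la(\pi(a^{-1})v).
\]
So $\la$ may be replaced by its average over $K$, which is a smooth linear form. The first estimate now follows from the moderate growth of the matrix coefficients of an irreducible representation \cite{Cas}.

For the second estimate, cover $C$ by finitely many left translates of $K$. We have:
\[
\vol(KaS_T/S_T)=\frac{\vol(K)}{\vol(S_T\cap a^{-1}Ka)}\ll[K:K\cap a^{-1}Ka],
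\]
and this index is bounded by a constant times a power of $\|a\|$.
\end{proof}

\begin{prop}\label{conv}
There is an integer $r_0$, depending only on $T$, $\pi$ and $\la$, such that:
\[
\int_{S/S_T}\vol(T\cap g^{-1}\La)^r\,|\la(\pi(g)^{-1}v)|\,dg<\infty
\]
for all $r\geqslant r_0$, all $v\in\pi$ and all lattices $\La\subset M$.
\end{prop}

\begin{proof}
For fixed $r$, the vectors $v$ for which the integral converges for all $\La$ form an $S$-stable subspace. It is therefore enough to treat one nonzero vector $v$.

As $k$ runs over $C$, the vectors $\pi(k)^{-1}v$ form a finite set, and the lattices $k^{-1}\La$ stay in a fixed lattice. By (\ref{cartan}) and Lemmas \ref{decay} and \ref{growth}, the integral is bounded by a multiple of $\sum_i\sum_a\|a\|^{2c-r}$. Here $a$ runs over a lattice in $A_i$, and $c$ does not depend on $r$ or $\La$. This sum is finite for $r>2c$.
\end{proof}

\section{Lifting irreducible representations}

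\subsection{}\label{weil}
Let $V=V_n$ and let $W$ be a skew-hermitian space. For $f$ in $\WW=\Hom_D(V,W)$, define $f^*:W\to V$ by $h(f^*w,v)=h(w,fv)$. The reduced trace of $f^*f'$ is a symplectic form on $\WW$, preserved by the commuting groups $G_n$ and $\U(W)$.

Fix a nontrivial character of $F$ and the corresponding smooth representation of the Heisenberg group of $\WW$. We recall the following facts from \cite[Chapters 2 and 3]{MVW} and \cite{Ku}.

\begin{itemize}
\item[{\bf W1}] Commuting elements of $\Sp(\WW)$ have commuting lifts in the metaplectic group. The metaplectic extension splits over $G_n$. The splitting is unique because $G_n$ is perfect.

\item[{\bf W2}] Write $\{V,W\}=\{M,N\}$, and suppose that $N$ has a hyperbolic basis $y_1,\dots,y_l,y'_1,\dots,y'_l$. Identify $\WW$ with $\Hom_D(N,M)$, using $f\mapsto f^*$ if $N=W$. The map $f\mapsto(f(y_i))_i$ from $\WW$ to $M^l$ has a Lagrangian kernel, and it gives a Schr\"odinger model $C_c^\infty(M^l)$.

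In this model the linear action of $\U(M)$ is a splitting. The Siegel parabolic subgroup of $\U(N)$ acts as follows, up to scalars. Its Levi factor $\GL_l(D)$ acts by right translations. Its unipotent radical acts by multiplication by all the additive characters of $\Gram(x)=(h(x_i,x_j))_{i,j}$.

\item[{\bf W3}] For a Lagrangian subspace $\LL\subset\WW$, the $\LL$-invariant linear forms on the Heisenberg representation make up a line. In the above model it is spanned by:
\[
\delta(\varphi)=\int_R\varphi(x)\chi(x)\,dx,
\]
where $R$ is the image of $\LL$ in $M^l$ and $\chi$ is a locally constant function of modulus $1$. If $\LL$ is the sum of its intersections with the two Lagrangians defining the model, then $\chi=1$.
\end{itemize}

Fix a symplectic basis $e_i,e'_i$ of $Y$, and use the hyperbolic basis $e_i,e'_i\ka^{-1}$ of $V$. We split the extension over $\U(W)$ by the linear action in the resulting model $C_c^\infty(W^n)$. We obtain a representation $\omega$ of $G_n\times\U(W)$. By {\bf W1}, the group $\U(M)$ acts linearly in the model $C_c^\infty(M^l)$ also when $M=V$.

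\subsection{}\label{delta}
Let $Z$ be an $E$-form of $W$, and put:
\[
\LL_Z=\{f\in\WW\ |\ f(Y)\subset Z\}.
\]
The condition on $f$ is equivalent to $h(Z,fY)\subset E$, hence by (\ref{formV}) to $f^*(Z)\subset Y\ka$. For $f,f'\in\LL_Z$, the map $f^*f'$ sends $Y$ into $Y\ka$. It therefore anticommutes with the map $j$ attached to $Y$, and its reduced trace is zero. As $\LL_Z$ has half the dimension of $\WW$, it is Lagrangian. Let $\delta_Z$ be the linear form given by {\bf W3}.

\begin{lemm}\label{invariance}
The form $\delta_Z$ is invariant under $H_n\times\U(Z)$. Moreover:
\begin{itemize}
\item[(i)] in the model $C_c^\infty(W^n)$, we have $R=Z^n$;
\item[(ii)] if $W$ and $Z=Z_\pm$ are as in Lemma \ref{twoforms}(ii), then $W$ has a hyperbolic basis for which $R=(Y\ka)^r\times V^{l-r}$, with $r=l$ or $r=l-1$.
\end{itemize}
\end{lemm}

\begin{proof}
In the model $C_c^\infty(W^n)$, the form $\delta_Z$ is integration over $Z^n$, with $\chi=1$. This gives (i) and the invariance under $\U(Z)$. The group $H_n$ stabilizes $\LL_Z$, so it multiplies $\delta_Z$ by a character. This character is trivial because $H_n$ is perfect.

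For (ii), note that $f\mapsto f^*|_Z$ identifies $\LL_Z$ with $\Hom_E(Z,Y\ka)$. For $Z_+$, let $y_1,\dots,y_l$ be a basis of a maximal isotropic subspace of $Z_+$. Then $R=(Y\ka)^l$.

For $Z_-$, choose $y_1,\dots,y_{l-1}$ in the same way in its hyperbolic part, and let $y_l=z_1\ka+z_2$. The vectors $y_1,\dots,y_{l-1},z_1,z_2$ are independent in $Z_-$. Hence $f^*(y_l)=f^*(z_1)\ka+f^*(z_2)$ runs over $Y\oplus Y\ka=V$, independently of the other $f^*(y_i)$.
\end{proof}

\subsection{}
Let $M,N,l$ be as in {\bf W2}, with $l\geqslant\dim M$. Put $S=\U(M)$, and let $\pi$ be an irreducible smooth representation of $S$. Consider:
\[
\Tt=\omega\otimes\pi=C_c^\infty(M^l,\pi).
\]
The group $\U(N)$ acts on it through $\omega$, and $S$ acts by $(g\cdot t)(x)=\pi(g)t(g^{-1}x)$. These two actions commute.

Let $\Omega\subset M^l$ be the open set of $l$-tuples which span $M$. Equivalently, $\Gram(x)$ has rank $\dim M$. The group $\GL_l(D)$ is transitive on $\Omega$. The group $S$ acts freely on $\Omega$, and for $x\in\Omega$ the map $g\mapsto gx$ is proper from $S$ to $M^l$. The fibres of $\Gram$ in $\Omega$ are the $S$-orbits, and $\Gram$ induces a homeomorphism from $S\backslash\Omega$ onto its image, which is a $\GL_l(D)$-orbit. For $t\in\Tt$ we set:
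\[
\Oo t(x)=\int_S\pi(g)^{-1}t(gx)\,dg,\qquad x\in\Omega.
\]

Let $\Tt_0=C_c^\infty(\Omega,\pi)$, and let $\Tt_1\subset\Tt$ be the $\U(N)$-submodule that it generates. We define:
\[
\Nn=\{t\in\Tt_1\ |\ \Oo(\omega(u)t)=0\ \text{for all}\ u\in\U(N)\},
\qquad
\Pi=\Tt_1/\Nn.
\]
Since $\U(N)$ is transitive on hyperbolic bases, the submodules $\Tt_1$ and $\Nn$ of $\omega\otimes\pi$ do not depend on the chosen basis.

\begin{prop}\label{irred}
The representation $\Pi$ of $\U(N)$ is irreducible.
\end{prop}

\begin{proof}
The map $\Omega\to S\backslash\Omega$ is a locally trivial principal bundle. Therefore $\Oo(\Tt_0)$ is the space of locally constant $S$-equivariant maps $\Omega\to\pi$ with compact support modulo $S$. In particular $\Pi\neq0$. For the same reason, the kernel of $\Oo$ on $\Tt_0$ is spanned by the $g\cdot t-t$. This kernel lies in $\Nn$, because the two actions commute.

Let $\Ss\subset\Tt_1$ be a submodule strictly containing $\Nn$. It contains an element $t$ with $\Oo t(x_0)\neq0$ for some $x_0\in\Omega$. By {\bf W2} and Fourier inversion, $\Ss$ is stable under multiplication by $\phi\circ\Gram$, for any locally constant compactly supported function $\phi$. Choose $\phi$ equal to $1$ at $\Gram(x_0)$ and supported on the open set of matrices of rank at least $\dim M$. We find that $\Ss_0=\Oo(\Ss\cap\Tt_0)$ is not zero.

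For $x\in\Omega$, let $\pi_x\subset\pi$ be the space of values at $x$ of the elements of $\Ss_0$. The action of $\GL_l(D)$ shows that $\pi_x$ does not depend on $x$. As $\pi_{gx}=\pi(g)\pi_x$, this space is $S$-stable, and so it equals $\pi$.

Any element of $\Oo(\Tt_0)$ thus agrees with an element of $\Ss_0$ near each point of $S\backslash\Omega$. A finite partition of its support, by functions of the form $\phi\circ\Gram$, shows that it lies in $\Ss_0$. Hence $\Ss_0=\Oo(\Tt_0)$. Since $\Ss$ contains the kernel of $\Oo$ on $\Tt_0$, it contains $\Tt_0$, and $\Ss=\Tt_1$.
\end{proof}

\section{Transfer of invariant forms}

\subsection{}
We keep the notation of \S3, and consider the two situations of Lemma \ref{invariance}:
\begin{itemize}
\item[(a)] $M=W$, $N=V_n$, $T=Z$ and $H^\sharp=H_n$;
\item[(b)] $M=V_n$, $N=W$ is hyperbolic, $T=Y\ka$ and $H^\sharp=\U(Z)$, with $Z=Z_\pm$.
\end{itemize}
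In both, $H^\sharp$ is a subgroup of $\U(N)$. In a suitable model, $\delta_Z$ is given by an $S_T\times H^\sharp$-invariant measure $\chi(x)\,dx$ on:
\[
R=T^r\times M^{l-r},\qquad r\geqslant l-1,
\]
with $r=l$ in case (a). For an $S_T$-invariant form $\la$ on $\pi$ and for $t\in\Tt$, we set:
\begin{equation}\label{transfer}
\la^\sharp(t)=\int_{S/S_T}\int_R\chi(x)\,\la\bigl(\pi(g)^{-1}t(gx)\bigr)\,dx\,dg.
\end{equation}

\begin{prop}\label{sharp}
Assume that $r\geqslant\dim M$, and that $r$ is at least the integer $r_0$ of Proposition \ref{conv}. The second assumption is not needed if $S=S_T$. Then:
\begin{itemize}
\item[(i)] the integral (\ref{transfer}) converges absolutely, and defines an $H^\sharp$-invariant linear form on $\Pi$;
\item[(ii)] this form is nonzero if $\la$ is nonzero;
\item[(iii)] in case (a), if $\la_+$ and $\la_-$ are attached to non-isometric $E$-forms $Z_+$ and $Z_-$, then $\la_+^\sharp+\la_-^\sharp=0$ on $\Pi$ implies $\la_+=0$ and $\la_-=0$.
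\end{itemize}
\end{prop}

\begin{proof}
(i) Let $t=\varphi\otimes v$, with $\varphi$ supported in $\La^l$ for a lattice $\La$. The volume of $g^{-1}\La$ in $M$ does not depend on $g$. Hence $\int_R|\varphi(gx)|\,dx$ is bounded by a constant times $\vol(T\cap g^{-1}\La)^r$, and Proposition \ref{conv} gives absolute convergence.

The inner integral equals $(\delta_Z\otimes\la)(g^{-1}\cdot t)$. Since $H^\sharp$ commutes with $S$ and fixes $\delta_Z$, the form $\la^\sharp$ is $H^\sharp$-invariant on $\Tt$.

It remains to see that it vanishes on $\Nn$. As $r\geqslant\dim_ET$, the set $R\cap\Omega$ has full measure in $R$. The group $S_T$ acts properly on it, so there is a locally constant function $\eta\geqslant0$ on $R\cap\Omega$ such that $\int_{S_T}\eta(s^{-1}x)\,ds=1$. The integrand $I(g,x)$ of (\ref{transfer}) satisfies $I(gs,x)=I(g,sx)$ for $s\in S_T$. Inserting $\eta$ and using Fubini's theorem, we get:
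\[
\la^\sharp(t)=\int_{R\cap\Omega}\int_S\eta(x)I(g,x)\,dg\,dx
=\int_{R\cap\Omega}\eta(x)\chi(x)\,\la(\Oo t(x))\,dx.
\]
This is zero for $t\in\Nn$.

(ii) Fix $v\in\pi$, and a point $x_0\in R$ whose first $r$ coordinates span $T$ over $E$. Choose a compact open subgroup $K\subset S$ fixing $v$, and a compact open neighbourhood $B\subset\Omega$ of $x_0$, such that $\chi$ is constant on $R\cap KB$.

Suppose that $gx\in B$ with $x\in R$. The first $r$ coordinates of $gx$ lie in $gT$, and they are close to those of $x_0$ if $B$ is small. So they span $gT$, and $gT$ is close to $T$ in the Grassmannian of $E$-subspaces of $M$. The orbit map from $S/S_T$ to this Grassmannian is a homeomorphism onto its image. After shrinking $B$, we therefore have $g\in KS_T$ whenever $gR$ meets $B$. It follows that:
\begin{equation}\label{test}
\la^\sharp(\mathbf{1}_B\otimes v)
=\chi(x_0)\,\la(v)\int_{KS_T/S_T}\vol(R\cap g^{-1}B)\,dg.
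\end{equation}
The last integral is positive, and $\mathbf{1}_B\otimes v$ belongs to $\Tt_0$. This proves (ii).

(iii) Apply the argument of (ii) to $T=Z_+$. If $gZ_-^n$ met $B$, then $gZ_-$ would be an $E$-form close to $Z_+$. For small $B$ it would be isometric to $Z_+$, because the discriminant of a nondegenerate form is locally constant modulo norms. This is impossible, so $\la_-^\sharp(\mathbf{1}_B\otimes v)=0$. By (\ref{test}), the assumption gives $\la_+(v)=0$. As $v$ is arbitrary, $\la_+=0$, and then $\la_-=0$ by (ii).
\end{proof}

\subsection{}\label{proofA}
We now prove Theorem \ref{ThA}. Goodness is Proposition \ref{good}. Let $n\geqslant1$, let $M=W$ be the line of Lemma \ref{twoforms}(i), and let $\pi$ be the trivial character of $S=E^1$. Both $Z_+$ and $Z_-$ are stable under $S$. By Propositions \ref{irred} and \ref{sharp}, the representation $\Pi$ of $G_n$ is irreducible and has two independent $H_n$-invariant forms.

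Here $\Oo t$ is the restriction to the dense set $\Omega$ of the average of $t$ over $E^1$. This average commutes with $G_n$, so it identifies $\Pi$ with a subrepresentation of $\omega$. Hence $\Pi$ is unitary. Its contragredient is its complex conjugate, and so $m(\Pi)m(\Pi^\vee)\geqslant4$. The Gelfand--Kazhdan criterion shows that $(G_n,H_n)$ is not a GK pair. \qed

\subsection{}\label{proofB}
Theorem \ref{ThB} follows by induction from Theorem \ref{ThA} and the next result.

\begin{prop}
Suppose that, for some $m\geqslant1$, the group $G_m$ has an irreducible representation $\pi$ of multiplicity at least $d$. Then, for all sufficiently large $n$, the group $G_n$ has an irreducible representation of multiplicity at least $2d$.
\end{prop}

\begin{proof}
Fix a $d$-dimensional space of $H_m$-invariant forms on $\pi$. Let $W$ be hyperbolic of dimension $2l$. We take $l-1$ larger than $2m$, and larger than the integers $r_0$ attached to a basis of this space.

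Let $\pi'$ be the irreducible representation of $\U(W)$ obtained from $\pi$ by Proposition \ref{irred}. Recall that it does not depend on the hyperbolic basis of $W$. We may thus apply Proposition \ref{sharp}, in case (b), to $Z_+$ and then to $Z_-$. We obtain spaces of dimension $d$:
\[
X_+\subset\Hom_{\U(Z_+)}(\pi',\CC),\qquad
X_-\subset\Hom_{\U(Z_-)}(\pi',\CC).
\]

Now let $n$ be larger than $2l$, and larger than the integers $r_0$ attached to bases of $X_+$ and $X_-$. Let $\Pi$ be the irreducible representation of $G_n$ obtained from $\pi'$. By Proposition \ref{sharp}, in case (a), the map $(\la_+,\la_-)\mapsto\la_+^\sharp+\la_-^\sharp$ embeds $X_+\oplus X_-$ in $\Hom_{H_n}(\Pi,\CC)$.
\end{proof}

\section{The smallest example}

In this section $n=1$. Thus $H_1=\mathrm{SL}_2(E)$, and $Y$ has a basis $e,e'$ with $\langle e,e'\rangle=1$. The arguments do not use \S\S2--4.

\subsection{}\label{proofC}
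Let $\mathfrak{p}$ be the $(-1)$-eigenspace of $\s$ in the Lie algebra of $G$. We recall the definition of \cite[\S7.4]{AG1} in the case where $H$ fixes no nonzero vector of $\mathfrak{p}$.

\begin{defi}\label{defreg}
An element $g\in G$ is \emph{admissible} if:
\begin{itemize}
\item[(i)] $\Ad(g)$ commutes with $\s$;
\item[(ii)] the image of $H$ in $\GL(\mathfrak{p})$ has index at most $2$ in the group generated by it and $\Ad(g)$;
\item[(iii)] $\Ad(g)$ preserves each closed $H$-orbit in $\mathfrak{p}$.
\end{itemize}
The pair is \emph{regular} if, for each admissible $g$, the following implication holds. If all $H$-invariant distributions on the complement of the nilpotent cone are $\Ad(g)$-invariant, then so are all $H$-invariant distributions on $\mathfrak{p}$.
\end{defi}

\begin{proof}[Proof of Theorem \ref{ThC}]
An element of $\mathfrak{p}$ is the $D$-linear extension of a map $y\mapsto\xi(y)\ka$, where $\xi$ is a conjugate-linear endomorphism of $Y$. By (\ref{formV}), the only condition on $\xi$ is that:
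\[
\gamma(y,y')=\iota^{-1}\langle y,\xi y'\rangle
\]
be a hermitian form on $Y$. This identifies $\mathfrak{p}$, equivariantly, with the space of hermitian forms. We use the coordinates $x=\gamma(e,e)$, $x'=\gamma(e',e')$ and $z=\gamma(e,e')$. The nilpotent cone is the zero set of $\det\gamma=xx'-z\bar z$.

Two nondegenerate hermitian forms with the same determinant are isometric, since $F$ is $p$-adic. The determinant of an isometry between them lies in $E^1$, and it can be made equal to $1$ by composing with a unitary transformation. Hence the closed $H_1$-orbits are $\{0\}$ and the sets $\{\det\gamma=c\}$ with $c\neq0$.

Let $\alpha$ be the conjugate-linear map such that $\alpha(e)=e$ and $\alpha(e')=-b^{-1}e'$. By (\ref{formV}), the map $y\mapsto\alpha(y)\ka$ extends to an element $g$ of $G_1$. We have $\s(g)=-g$, so $g$ normalizes $H_1$ and $g^2\in H_1$. The map $\Ad(g)$ sends $\xi$ to $\alpha\xi\alpha^{-1}$, that is:
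\[
\Ad(g):(x,x',z)\longmapsto(b^{-1}x,\ bx',\ -\bar z).
\]
It preserves the determinant, so $g$ is admissible. It also preserves every $H_1$-orbit outside the nilpotent cone. By the Gelfand--Kazhdan principle \cite[\S6]{BZ}, it fixes all $H_1$-invariant distributions on that open set.

On the other hand, the map $\ell\mapsto\ell\otimes\bar\ell$ from the dual of $Y$ to $\mathfrak{p}$ is proper and equivariant. The image of Haar measure is thus an $H_1$-invariant measure on $\mathfrak{p}$. Its support consists of the forms of rank at most $1$ whose values are norms. Since $b$ is not a norm, $\Ad(g)$ does not preserve this support.
\end{proof}

\subsection{}
Suppose that $E$ is unramified and that $b$ is a uniformizer. Let $\mathfrak{o}$ be the ring of integers of $E$, and $q$ the cardinality of the residue field of $F$. In this case the two invariant forms can be read on the building of $G_1$, which is a tree.

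The $E$-component $h_1$ of $h$ is a hermitian form over $E$, for which $Y$ and $Y\ka$ are maximal isotropic subspaces. Write $\La^*$ for the $h_1$-dual of a lattice $\La$. The vertices of the tree are the lattices over the maximal order of $D$ of the following two kinds: those with $\La=\La^*$, and those with $\Delta=\Delta^*\ka$. The neighbours of $\Delta$ are the $q+1$ self-dual lattices between $\Delta$ and $\Delta^*$.

Call a function on the self-dual vertices \emph{harmonic} if its sum over the neighbours of each $\Delta$ is zero. Harmonic functions are the linear forms on a quotient $J$ of the space of finitely supported functions. A harmonic function invariant under an Iwahori subgroup is determined by one value, and $J$ is generated by an Iwahori-fixed vector. By Borel's theorem \cite{Bo}, $J$ is irreducible if it is not zero.

Let $T$ be $Y$ or $Y\ka$. Normalize its Haar measure so that $\vol(T\cap\La)=q^{2d_T(\La)}$ with $d_T(\La)\in\mathbf{Z}$, and set:
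\[
f_T(\La)=(-q)^{d_T(\La)}.
\]
This function is $H_1$-invariant. The lattice $\Delta+(T\cap\Delta^*)$ is self-dual, so it is a neighbour of $\Delta$. The $q$ other neighbours meet $T$ in $T\cap\Delta$, which has index $q^2$ in $T\cap\Delta^*$. Hence $f_T$ is harmonic.

Finally, put $P=e\mathfrak{o}+e'\mathfrak{o}$ and $P'=e\mathfrak{o}+e'b^{-1}\mathfrak{o}$. The lattices:
\[
\La=P\oplus P\ka^{-1},\qquad \La'=P'\oplus P'\ka
\]
are self-dual vertices fixed by $\s$. In passing from $\La$ to $\La'$, the integer $d_Y$ increases by $1$ and $d_{Y\ka}$ decreases by $1$. Thus $f_Y$ and $f_{Y\ka}$ are independent, and $m(J)\geqslant2$.

The map $\tau$ acts by a scalar on $\La/\La\ka$ and on $\La'/\La'\ka$. So all neighbours of $\La$ and $\La'$ are fixed by $\s$, and every $\s$-stable apartment through them is fixed pointwise. This is the behaviour of non-split groups that was observed, for another pair, in \cite[\S5.3]{DS}.

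\end{document}
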